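# Power-law divergence of the effective conductivity at the percolation threshold in dimensions three, four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each edge of $\mathbb Z^d$ is independently a perfect conductor with probability $p$, and a unit resistor otherwise. Since the 1970s, the effective conductivity of this network has been predicted to diverge like a power of $p_c-p$ when $d<6$. We prove a power-law lower bound for $d=3,4,5$. We also prove a power-law lower bound in the contrast for two-phase networks at $p_c$. The first bound complements an upper bound from the shorted networks of Gérard-Varet and Girodroux-Lavigne. The proof uses an entropy inequality for distinct percolation clusters.

## 1 Introduction

A random conductor whose two phases have comparable conductivities is well described by homogenization theory. Much less is understood when the contrast is large and the better phase is about to percolate. The standard model is Bernoulli bond percolation on $\mathbb Z^d$ with parameter $p$, with conductance $\Lambda\in[1,\infty]$ on open edges and $1$ on closed edges. Let $\sigma(p,\Lambda)$ be its effective conductivity. For $\Lambda=\infty$ the potential is constant on every cluster. This is the lattice form of the problem of stiff inclusions, and $\sigma(p,\infty)$ is also the dielectric constant of a metal–insulator mixture.

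Efros and Shklovskii [7] and Straley [21] predicted that
$$
\sigma(p,\infty)\approx (p_c-p)^{-s}\quad(p\uparrow p_c),\qquad \sigma(p_c,\Lambda)\approx\Lambda^{u}\quad(\Lambda\to\infty).\tag{1.1}
$$
The exponents are expected to be positive exactly when $d<6$. Simulations support both laws and place $s$ between $0.7$ and $0.8$ for $d=3$ [14, 22].

In the plane, duality [17, 6] gives $\sigma(p_c,\Lambda)=\sqrt\Lambda$. It also turns the first law into a question on supercritical percolation, to which Kesten's power estimates [18] apply. For $d\ge3$, as far as we know, it has remained open whether the two quantities in (1.1) diverge at all. Golden obtained exponent inequalities for a hierarchical model [10], and scaling relations under the assumption that power laws hold [11]. The recent work [13] concerns the other side of the threshold, in high dimensions. The announced absence of an infinite cluster at $p_c$ [20] gives no lower bound on $\sigma$, and we do not use it.

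The available theory of stiff inclusions [16, 9, 5] goes in the opposite direction: it gives conditions under which the conductivity is finite. Gérard-Varet and Girodroux-Lavigne [9] reduce that question to a network with one free potential per inclusion. They show that a group of inclusions can be *shorted* into a single node, at a cost controlled by its squared diameter. In the present model their argument gives
$$
\sigma(p,\infty)\le 1+4d\,\mathbb E\,\mathrm{diam}(K_0)^2,\tag{1.2}
$$
where $K_0$ is the cluster of the origin.

Our purpose is to show that, for $3\le d\le5$, no choice of node potentials avoids a power of this cost. We examine the shorts scale by scale. On a positive fraction of the scales they force the energy up by a fixed factor, and these factors multiply.

The main difficulty is that the field may concentrate in rare regions where this mechanism fails, so the failure probability must be exponentially small in the number of scales. Independence between scales is not available, since nearby points may be connected only through long detours. Two tools deal with this.

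- The notion of a *laminar cube* singles out the cubes in which the shorts are compatible with a nearly affine potential.
- An *entropy inequality for distinct clusters* replaces independence. It is an approximate form of Shearer's inequality [3]. Relative entropy along the exploration of a cluster was used earlier by Dewan and Muirhead [4].

The paper is organized as follows. Section 2 contains the definitions and results. Section 3 collects preliminary estimates, and Section 4 proves the results. Section 5 discusses the restriction on the dimension and a continuum version.

## 2 Statements of the main results

Unless stated otherwise, $d\in\{3,4,5\}$. The constants $c,C>0$ depend only on $d$.

### 2.1 Reminder on percolation

Clusters are viewed as sets of vertices. We write $K_y$ for the cluster of $y$, $\sum_K$ for a sum over all clusters, and $\chi=\chi(p)=\mathbb E|K_0|$. We use three known facts.

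**(P1)** [1, 12] On $[0,p_c)$, the function $\chi$ is finite, continuous and increasing. Moreover $\chi(p)\ge c/(p_c-p)$ and $\mathbb E|K_0|^2\le\chi^3$.

**(P2)** (BK inequality [12]) If $\mathcal A_1,\dots,\mathcal A_r$ are increasing families of sets of vertices, then
$$
\mathbb P\big(K_{y_1},\dots,K_{y_r}\text{ are distinct and }K_{y_l}\in\mathcal A_l\text{ for all }l\big)\le\prod_l\mathbb P(K_{y_l}\in\mathcal A_l).
$$
Likewise, the probability that $r$ distinct clusters each have at least $m$ points in a given set is at most the $r$-th power of the probability that one does.

**(P3)** (Hutchcroft [15, Section 2]) Let $A$ be finite and nonempty. Let $M$ be the least integer such that $\mathbb P(\max_K|K\cap A|\ge M)\le e^{-1}$. Then $\mathbb P(\max_K|K\cap A|\ge\alpha M)\le e^{-\alpha/9}$ for all $\alpha\ge1$.

### 2.2 The shorted network

Let $\nabla_if(y)=f(y+e_i)-f(y)$. A random function $\Psi:\mathbb Z^d\to\mathbb R$ is *admissible* if $\nabla\Psi$ is a stationary, square integrable function of the configuration with $\mathbb E\nabla\Psi=e_1$. We set
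$$
\sigma(p,\Lambda)=\inf_{\Psi\text{ admissible}}\ \mathbb E\sum_{i=1}^d \mathbf a_i\,|\nabla_i\Psi(0)|^2 ,
$$
where $\mathbf a_i\in\{1,\Lambda\}$ is the conductance of $\{0,e_i\}$ and $\infty\cdot0=0$.

Clearly $\sigma\ge1$. Also, $\sigma$ is nondecreasing in $p$. To see this, use the monotone coupling, condition $\nabla\Psi$ on the smaller configuration, and apply Jensen's inequality.

To obtain (1.2) for $p<p_c$, take for $\Psi(y)$ the first coordinate of the center of mass of $K_y$, as in [9]. Then $\Psi(y)-y_1$ is stationary and bounded by $\mathrm{diam}(K_y)$.

### 2.3 Laminar cubes

We fix the exponents
$$
q=\tfrac85,\qquad \gamma=\tfrac1{100},\qquad D=\tfrac dq-2\gamma,\qquad \rho=\tfrac{39}{20},
$$
and an integer $b$, which is always assumed larger than a threshold depending only on $d$. Until Section 4.4, the constants $c,C$ do not depend on $b$.

A *cube of level* $j\ge0$ is a set $b^jz+\{0,\dots,b^j-1\}^d$ with $z\in\mathbb Z^d$. The one containing $y$ is $Q_j(y)$, and $\langle\cdot\rangle_Q$ is the average over $Q$. If $Q'\subset Q$ have levels $k-h$ and $k$, then $h=h(Q')$ is the *depth* of $Q'$ in $Q$. Cubes of depth one are *children*. The *content* of a set $A$ in $Q$ is
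$$
\mathrm{cont}_Q(A)=\min\sum_{Q'} b^{-Dh(Q')}\in[0,1],
$$
where the minimum is over coverings of $A\cap Q$ by cubes $Q'\subset Q$. For a unit vector $\xi$, a *$\xi$-slab of width $v$* is a set $\{y: t\le \xi\cdot y\le t+v\}$.

**Definition 2.1 (Laminar cube).** A cube $Q$ of level $k\ge1$ is *laminar* if there are a unit vector $\xi$ and a set $W\subset Q$ with $\mathrm{cont}_Q(W)\le b^{-2d}$ such that, for each cluster $K$, the set $(K\cap Q)\setminus W$ lies in some $\xi$-slab of width $b^{k-2}/(2d)$.

Such a slab meets at most $Cb^{d-1}$ children of $Q$. We denote by $N_k(y)$ the number of non-laminar cubes among $Q_1(y),\dots,Q_k(y)$.

### 2.4 Divergence results

**Theorem 2.2 (Power-law divergence).** *Let $d\in\{3,4,5\}$. There are $c,\kappa>0$ such that, for all $p\le p_c$ and $\Lambda\in[1,\infty]$,*
$$
\sigma(p,\Lambda)\ge c\min\{\chi(p),\Lambda\}^{\kappa}.
$$
*In particular, after decreasing $c$,*
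$$
\sigma(p,\infty)\ge c\,(p_c-p)^{-\kappa}\quad(p<p_c),\qquad \sigma(p_c,\Lambda)\ge c\,\Lambda^{\kappa}.
$$

Two remarks are in order.

i) With (1.2) and (P1), we get $c\chi^\kappa\le\sigma(p,\infty)\le C\chi^3$ for $p<p_c$. We also get the converse $\sigma(p,\infty)\ge c\,(\mathbb E\,\mathrm{diam}(K_0)^2)^{\kappa/3}$ to (1.2).

ii) The theorem shows that the exponents in (1.1), defined as lower limits, are positive. It does not show that the limits exist, and our $\kappa$ is far below the predicted values.

The theorem follows from one probabilistic and one deterministic statement.

**Proposition 2.3 (Many scales are not laminar).** *Let $p\in[p_c/2,p_c)$, and let $n$ be the least integer with $b^n\ge16\chi^2$. Assume $n\ge1000$. If $x$ is uniform in $Q_n(0)$ and independent of the percolation, then*
$$
\mathbb P\big(N_n(x)\le n/1600\big)\le 2e^{-n}.
$$

**Proposition 2.4 (Cost of the shorts).** *There is $\eta=\eta(b,d)>0$ with the following property. If $Q$ has level $k$ and $f:\mathbb Z^d\to\mathbb R$ is constant on $K\cap Q$ for every cluster $K$, then*
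$$
|\langle\nabla f\rangle_Q|^\rho\le\big\langle|\nabla f|^\rho\, e^{-\eta N_k}\big\rangle_Q .
$$

## 3 Preliminary estimates

From here until the end of Section 4.2, $p$ and $n$ are as in Proposition 2.3. In particular all clusters are almost surely finite, and $p(1-p)\ge c$.

### 3.1 An entropy inequality for distinct clusters

Let $H$ denote relative entropy. For a law $\nu\ll\mathbb P$ on configurations, let $\nu_y$ and $\mathbb P_y$ be the laws of $K_y$ under $\nu$ and $\mathbb P$.

**Lemma 3.1.** *Let $X$ be a finite set whose points lie $\nu$-almost surely in distinct clusters. Then*
$$
\frac{p(1-p)}2\sum_{y\in X}H(\nu_y|\mathbb P_y)\le H(\nu|\mathbb P).
$$

*Proof.* Explore $K_y$ starting from the set $\{y\}$. At each step, examine the first unexamined edge, in a fixed order, that has exactly one endpoint in the current set. If it is open, add its outer endpoint to the set.

A non-terminal history $\zeta$ of this exploration, viewed as an event, determines the next edge. Let $\alpha_\zeta$ be the $\nu$-probability, given $\zeta$, that this edge is open. The chain rule gives
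$$
H(\nu_y|\mathbb P_y)\le\sum_\zeta\nu(\zeta)\frac{(\alpha_\zeta-p)^2}{p(1-p)}.\tag{3.1}
$$

Now take independent uniform variables $U_y\in[0,1]$, $y\in X$, independent of the configuration. Run the explorations one after another, in increasing order of $U_y$. Call a step *fresh* if no earlier exploration has examined its edge.

At a fresh step, the conditional probability that the edge is open, given all the $U_y$ and the earlier outcomes, equals $p$ under $\mathbb P$. Call it $\alpha$ under $\nu$. The chain rule and Pinsker's inequality give
$$
H(\nu|\mathbb P)\ge2\,\mathbb E_\nu\sum_{\text{fresh steps}}(\alpha-p)^2.\tag{3.2}
$$

Under $\nu$, the step $(y,\zeta)$ fails to be fresh exactly when its outer endpoint lies in $K_{y'}$ for some $y'\in X\setminus\{y\}$ with $U_{y'}<U_y$. Such a $y'$ is unique, and the edge is then closed. Let $\beta_\zeta$ be the probability, given $\zeta$, that the outer endpoint lies in the cluster of another point of $X$. Given $\zeta$ and $U_y=u$, the step is therefore fresh with probability $1-u\beta_\zeta$. It is fresh and open with probability $\alpha_\zeta$.

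By the Cauchy–Schwarz inequality, the step $(y,\zeta)$ contributes to the right side of (3.2) at least
$$
2\nu(\zeta)\int_0^1\big(\alpha_\zeta-p+pu\beta_\zeta\big)^2du\ \ge\ \tfrac12\nu(\zeta)(\alpha_\zeta-p)^2.
$$
Here we used $\int_0^1(A+Bu)^2du\ge A^2/4$. Sum over $(y,\zeta)$ and compare with (3.1). ∎

A *weight* is a finitely supported function $w:\mathbb Z^d\to[0,\infty)$. We write
$$
w(K)=\sum_{y\in K}w(y),\qquad \mathcal H(w)=\sum_yw(y)H(\nu_y|\mathbb P_y).
$$

**Lemma 3.2.** *Let $\nu=\mathbb P(\cdot\,|\mathcal B)$, where $\mathbb P(\mathcal B)>0$, and let $w$ be a weight.*

*(i) If $w(K)\le1$ for all clusters on the event $\mathcal B$, then*
$$
c\,\mathcal H(w)\le\log\frac1{\mathbb P(\mathcal B)}+\mathbb E_\nu\sum_Kw(K)^2 .
$$

*(ii) If $Y=\sum_yw(y)g(K_y)$ with $0\le g\le1$, then $\big(\sqrt{\mathbb E_\nu Y}-\sqrt{\mathbb EY}\big)^2\le\mathcal H(w)$.*

*Proof.* (i) Sample $\omega$ from $\nu$. Independently in each cluster, mark at most one vertex, choosing $y$ with probability $w(y)$. Let $X$ be the set of marked vertices, and let $\nu^X$ be the law of $\omega$ given $X$.

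The measure $\mu(X)=e^{-\sum_yw(y)}\prod_{y\in X}w(y)$ has mass at most one. The mutual information $I$ of $\omega$ and $X$ is thus at most the mean relative entropy, with respect to $\mu$, of the law of $X$ given $\omega$. That is,
$$
I\le\mathbb E_\nu\sum_K\big[w(K)+(1-w(K))\log(1-w(K))\big]\le\mathbb E_\nu\sum_Kw(K)^2.
$$

The mean of $H(\nu^X|\mathbb P)$ equals $H(\nu|\mathbb P)+I$, and $H(\nu|\mathbb P)=\log(1/\mathbb P(\mathcal B))$. Apply Lemma 3.1 to each $\nu^X$. The event $\{y\in X\}$ has probability $w(y)$ and is independent of $\omega$. By convexity of the entropy, the mean of $\mathbf 1_{y\in X}H(\nu^X_y|\mathbb P_y)$ is therefore at least $w(y)H(\nu_y|\mathbb P_y)$. This proves (i).

(ii) We have $\sum_A(\sqrt{\nu_y(A)}-\sqrt{\mathbb P_y(A)})^2\le H(\nu_y|\mathbb P_y)$. Apply the triangle inequality in $\ell^2$, with weight $w(y)g(A)$ on the pairs $(y,A)$. ∎

### 3.2 Traces of clusters in cubes

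For a cube $Q$ of level $j$, set
$$
S_j(t)=\mathbb E\sum_K(|K\cap Q|-t)_+,\qquad m_j^q=\max_{t>0}t^{q-1}S_j(t),\qquad z_j=b^{-jd}m_j^q .
$$
Let $t_j$ be a maximizer. For $v>0$, let
$$
Z_{Q,v}(K)=\frac{|K\cap Q|}{v}\,\mathbf 1_{|K\cap Q|\ge v}.
$$

**Lemma 3.3.** *For $Q$ of level $j$, $u>0$ and $r\ge q$,*
$$
b^{d/q}m_j\le m_{j+1}\le b^dm_j,\tag{3.3}
$$
$$
\mathbb E\sum_KZ_{Q,um_j}(K)\le C_r\,u^{-r},\quad\text{with } C_q=4,\tag{3.4}
$$
$$
S_j(t_j)\ge c\,m_j.\tag{3.5}
$$

*Proof.* For $x_1,\dots,x_N\ge0$,
$$
\sum_i(x_i-t)_+\le\Big(\sum_ix_i-t\Big)_+\le\sum_i(x_i-t/N)_+ .\tag{3.6}
$$
Hence $b^dS_j(t)\le S_{j+1}(t)\le b^dS_j(tb^{-d})$, which gives (3.3).

The case $r=q$ of (3.4) follows from $x\mathbf 1_{x\ge v}\le2(x-v/2)_+$. Since $m_j\ge m_0\ge c$, this case shows that $M\le Cm_j$ in (P3). By (P3) and (P2), the expected number of clusters with $|K\cap Q|\ge um_j$ is then at most $Ce^{-cu}$ for $u\ge C$. A dyadic sum gives (3.4) for $u\ge C$. For smaller $u$, it follows from the case $r=q$.

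Finally, (3.4) with $r=2$ gives $m_j^q=t_j^{q-1}S_j(t_j)\le Ct_j^{q-2}m_j^2$. Thus $t_j\le Cm_j$, and (3.5) follows. ∎

A level $k\in\{2,\dots,n-1\}$ is *regular* if $z_{k-1}\ge16z_{k-2}$.

**Lemma 3.4.** *At least $n/50$ levels are regular.*

*Proof.* Let $t_*=\lceil2\chi^2\rceil\le b^n/4$, and let $Q$ have level $n$. Suppose that $y$ is at distance at least $b^n/4$ from the complement of $Q$, and that $t\le t_*$ is an integer. Then $|K_y|\ge t$ implies $|K_y\cap Q|\ge t$. Summing over such $y$ and using (3.4), we get $\mathbb P(|K_0|\ge t)\le Cz_nt^{1-q}$. By (P1),
$$
\frac\chi2\le\chi-\frac{\mathbb E|K_0|^2}{t_*}\le\mathbb E\min(|K_0|,t_*)\le Cz_nt_*^{2-q}.
$$
Therefore $z_n\ge c\chi^{2q-3}=c\chi^{1/5}\ge c\,b^{(n-1)/10}$.

On the other hand $z_0\le1$, and $z_{j+1}\le b^{d(q-1)}z_j\le b^3z_j$ by (3.3). If $n_*$ levels are regular, then $z_n\le16^nb^{3(n_*+2)}$. For $b$ large and $n\ge1000$, the two bounds force $n_*\ge n/50$. ∎

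Let $k$ be regular, and write $t=t_{k-1}$ and $S=S_{k-1}(t)$. For a unit vector $\xi$ and a finite set $A$, define
$$
G_\xi(A)=\min\Big\{(|A|-t)_+,\ \min_V|A\setminus V|\Big\},
$$
where $V$ runs over the $\xi$-slabs of width $b^{k-2}/d$.

**Lemma 3.5.** *There is $c_1=c_1(d)>0$ such that, for every cube $Q$ of regular level $k$, every $\xi$ and every $y\in Q$,*
$$
\mathbb E\sum_KG_\xi(K\cap Q)\ge c_1b^dS,\qquad \mathbb P(|K_y\cap Q|>t)\le \frac{Cb^{2d}S}{|Q|}.
$$

*Proof.* Let $\Gamma$ be the group of signed permutations of the coordinates. For any vector $v$, we have $\max_{g\in\Gamma}|g\xi\cdot v|\ge|v|_\infty/\sqrt d$. If we choose one $g\xi$-slab of width $b^{k-2}/d$ for each $g$, their intersection thus meets at most $2^d$ cubes of level $k-2$.

Consequently, for a subset $A$ of a cube $Q'$ of level $k-1$,
$$
\sum_{g\in\Gamma}G_{g\xi}(A)\ge(|A|-t)_+-\sum_{Q''\text{ child of }Q'}\big(|A\cap Q''|-2^{-d}t\big)_+ .
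$$
Indeed, this is obvious if one of the minima equals $(|A|-t)_+$. Otherwise $|A|>t$, and the left side is at least the number of points of $A$ outside the intersection of the optimal slabs.

Take $A=K\cap Q'$, sum over $K$ and take expectations. The right side becomes
$$
S-b^dS_{k-2}(2^{-d}t)\ \ge\ S\Big(1-2^{d(q-1)}\frac{z_{k-2}}{z_{k-1}}\Big)\ \ge\ \frac S2 .
$$
By lattice symmetry, the $|\Gamma|$ terms on the left have the same expectation. Moreover $G_\xi$ is superadditive on disjoint sets, as a minimum of superadditive functions. Summing over the children $Q'$ of $Q$ proves the first bound, with $c_1=1/(2|\Gamma|)$.

For the second bound, let $\hat Q$ be the union of $Q$ and its $3^d-1$ neighbors. It consists of $N=(3b)^d$ cubes of level $k-1$. By translation invariance, $\mathbb P(|K_y\cap Q|>t)\le\mathbb P(|K_{y'}\cap\hat Q|>t)$ for all $y'\in Q$. Sum over $y'$ and use (3.6):
$$
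|Q|\,\mathbb P(|K_y\cap Q|>t)\le2\,\mathbb E\sum_K\big(|K\cap\hat Q|-\tfrac t2\big)_+\le2NS_{k-1}\Big(\frac t{2N}\Big)\le(2N)^qS .\qquad∎
$$

### 3.3 A single cluster in laminar cubes

The next lemma is deterministic.

**Lemma 3.6.** *Let $K$ be a cluster and $Q$ a cube of level $k=j+L$. The proportion of points $y\in Q$ such that*
$$
\mathrm{cont}_{Q_j(y)}(K)\ge b^{-L/8}\quad\text{and}\quad N_k(y)-N_j(y)\le L/2
$$
*is at most $b^{-L/8}$.*

*Proof.* For a cube $Q'$ of level $i\ge j$, let
$$
\Phi(Q')=\sum_{Q''\subset Q'\text{ of level }j}\mathrm{cont}_{Q''}(K)\;b^{-(N_i-N_j)(Q'')/2}.
$$
This makes sense because $N_i-N_j$ is constant on $Q''$. We show by induction on $i$ that $\Phi(Q')\le b^{(d-1/2)(i-j)}$. The case $i=j$ is clear. If $Q'$ is not laminar, then $\Phi(Q')$ is $b^{-1/2}$ times the sum of $\Phi$ over its children, and the bound follows.

If $Q'$ is laminar, cover $K\cap Q'$ by an optimal covering of $W$ and by $Cb^{d-1}$ children. All these cubes have level $r<i$. Those with $r\ge j$ contribute at most $b^{(d-1/2)(r-j)}$ each, by induction. In the remaining cubes of level $j$, the set $K$ is covered by those with $r<j$, which contribute at most $b^{D(r-j)}$ each. Since $D\le d-1/2$,
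$$
\Phi(Q')\le\big(b^{-2d}+Cb^{-1/2}\big)\,b^{(d-1/2)(i-j)},
$$
which closes the induction.

Each cube of level $j$ with the two stated properties contributes at least $b^{-3L/8}$ to $\Phi(Q)$. There are therefore at most $b^{dL-L/8}$ of them. ∎

## 4 Proofs of the main results

We separate the levels at which some cluster is important over a whole range of scales from the other levels. For $x\in Q_n(0)$ and $0\le k\le n$, define
$$
u_k(K)=\max_{Q'\subset Q_k(x)}\frac{|K\cap Q'|}{b^{\gamma h}m_{k-h}},\qquad h=h(Q').
$$
Let $\delta=\gamma/(32d(d+1))$. A cluster $K$ *links* two levels $j<k$ if
$$
\min\{u_j(K),u_k(K)\}\ge b^{-\delta(k-j)}.
$$
If $K$ links some pair, let $j$ and $k$ be the lowest and highest levels occurring in its linked pairs. Then $K$ links $j$ and $k$ as well, because the threshold decreases with the distance. We call $[j,k]$ the *span* of $K$, and $k-j$ its *length*. A level is *covered* if it belongs to the span of some cluster.

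We have $u_{k+1}\ge b^{-\gamma}u_k$. Hence, for $k<n$,
$$
k\text{ uncovered}\ \Longrightarrow\ u_k(K)<b^\gamma\ \text{ for all }K.\tag{4.1}
$$

### 4.1 Uncovered levels

**Lemma 4.1.** *Fix $x$ and a set $J$ of regular levels. The probability that every $k\in J$ is uncovered and has $Q_k(x)$ laminar is at most $b^{-|J|}$.*

*Proof.* *Step 1: an alternative.* Let $\Xi$ be a $b^{-2}/(2d^{3/2})$-net of the unit sphere with $|\Xi|\le Cb^{2d}$. Let $k\in J$, suppose that $Q=Q_k(x)$ is laminar, and use the notation of Lemma 3.5.

Replacing the direction in Definition 2.1 by a nearby $\xi\in\Xi$ at most doubles the width of the slabs inside $Q$. For this $\xi$,
$$
G_\xi(K\cap Q)\le|K\cap W|\,\mathbf 1_{|K\cap Q|>t}\quad\text{for all }K.
$$
Let $T(Q')=\#\{y\in Q':|K_y\cap Q|>t\}$. Sum over $K$ and use an optimal covering of $W$. We find that one of the following holds.

- **(A)** For some $\xi\in\Xi$, $\ \sum_KG_\xi(K\cap Q)\le\frac14c_1b^dS$.
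- **(B)** For some cube $Q'\subset Q$, of depth $h$, $\ T(Q')\ge\frac14c_1b^{3d-Dh}S$.

For each $k\in J$, fix a choice: either a direction $\xi$, in which case we set $h_k=0$, or a cube $Q'$, of depth $h_k$. Let $\mathcal B$ be the event that every $k\in J$ is uncovered, has $Q_k(x)$ laminar, and satisfies (A) or (B) with the chosen object. We shall prove that
$$
\mathbb P(\mathcal B)\le\prod_{k\in J}\exp\big(-c\,b^{1/20+\gamma h_k}\big).\tag{4.2}
$$
Summing over the choices then proves the lemma, since for $b$ large
$$
Cb^{2d}e^{-cb^{1/20}}+\sum_{h\ge0}b^{dh}e^{-cb^{1/20+\gamma h}}\le b^{-1}.
$$
We may assume $\mathbb P(\mathcal B)>0$, and we set $\nu=\mathbb P(\cdot\,|\mathcal B)$.

*Step 2: each level costs entropy.* In case (A), define
$$
\varphi_k=\frac{\mathbf 1_Q}{b^dm_{k-1}},\qquad Y_k=\sum_{y\in Q}\varphi_k(y)\frac{G_\xi(K_y\cap Q)}{|K_y\cap Q|}.
$$
Lemma 3.5 and (3.5) give $\mathbb E_\nu Y_k\le\frac14\mathbb EY_k$ and $\mathbb EY_k\ge c$.

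In case (B), with $h=h_k$, define
$$
\varphi_k=\frac{\mathbf 1_{Q'}}{b^{1+\gamma h}m_{k-h}},\qquad Y_k=\sum_y\varphi_k(y)\mathbf 1_{|K_y\cap Q|>t}.
$$
Lemma 3.5 gives $\mathbb ET(Q')\le Cb^{2d-dh}S$, so $\mathbb E_\nu Y_k\ge4\mathbb EY_k$. By (3.3), $m_{k-h}\le b^{d-hd/q}m_{k-1}$. With (3.5) and $d/q-D=2\gamma$, this yields $\mathbb E_\nu Y_k\ge cb^{\gamma h}$.

In both cases, Lemma 3.2(ii) shows that
$$
\mathcal H(\varphi_k)\ge c\,b^{\gamma h_k}.\tag{4.3}
$$

*Step 3: each cluster has small weight.* We claim that, on $\mathcal B$,
$$
\varphi_k(K)\le\min\{u_k(K),b^{-1/2}\}\quad\text{for all }K\text{ and all }k\in J.\tag{4.4}
$$
In case (B), $\varphi_k(K)\le u_k(K)/b$, and (4.1) applies.

In case (A), $\varphi_k(K)\le|K\cap Q|/m_k\le u_k(K)$. By (4.1) and (3.3), $K$ has at most $b^{2\gamma}m_{k-1}$ points in each child of $Q$, and at most $b^{\gamma-Dh}m_k$ points in each cube of depth $h$. Since $Q$ is laminar,
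$$
|K\cap Q|\le Cb^{d-1+2\gamma}m_{k-1}+b^{\gamma-2d}m_k .
$$
Thus $\varphi_k(K)\le Cb^{2\gamma-1}\le b^{-1/2}$, and (4.4) is proved.

Fix $K$ and order the numbers $u_k(K)$, $k\in J$, decreasingly. For $r\ge2$, the $r$-th one is less than $b^{-\delta(r-1)}$. Otherwise $K$ would link the two extreme levels among the first $r$, although they are uncovered. With (4.4), this gives
$$
\sum_{k\in J}\varphi_k(K)\le\max_k\varphi_k(K)^{9/10}\sum_{r\ge1}b^{-\delta(r-1)/10}\le2\max_k\varphi_k(K)^{9/10}.
$$
On $\mathcal B$, the weight $w=b^{1/20}\sum_{k\in J}\varphi_k$ therefore satisfies
$$
w(K)\le1,\qquad w(K)^2\le4b^{1/10}\sum_{k\in J}\varphi_k(K)^{9/5}.\tag{4.5}
$$

*Step 4: conclusion.* By (3.3) and (3.4), $\mathbb E\,\#\{K:\varphi_k(K)\ge v\}\le4v^{-8/5}$ in both cases. Integrating, we get
$$
\mathbb E\sum_K\varphi_k(K)^{9/5}\,\mathbf 1_{\varphi_k(K)\le b^{-1/2}}\le Cb^{-1/10}.
$$
Apply Lemma 3.2(ii) to the weight $\varphi_k$ and to $g(K)=(b^{1/2}\varphi_k(K))^{4/5}\mathbf 1_{\varphi_k(K)\le b^{-1/2}}$. In view of (4.4),
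$$
\mathbb E_\nu\sum_K\varphi_k(K)^{9/5}\le Cb^{-1/10}+2b^{-2/5}\mathcal H(\varphi_k).
$$
Lemma 3.2(i) and (4.5) now give
$$
c\,b^{1/20}\sum_{k\in J}\mathcal H(\varphi_k)\le\log\frac1{\mathbb P(\mathcal B)}+C|J|+8b^{-3/10}\sum_{k\in J}\mathcal H(\varphi_k).
$$
By (4.3), the last two terms are absorbed on the left for $b$ large, and (4.2) follows. ∎

### 4.2 Covered levels – Proposition 2.3

**Lemma 4.2.** *Let $x$ be uniform in $Q_n(0)$. The probability that at least $n/100$ levels are covered while $N_n(x)\le n/1600$ is at most $e^{-n}$.*

*Proof.* *Step 1: selection of spans.* Suppose the event occurs. Take a minimal family of spans that contains all covered levels, ordered by left endpoints. Its members of even rank are pairwise disjoint, and so are those of odd rank. The length of a span is at least half its cardinality. We thus find disjoint spans of total length at least $n/400$. They belong to distinct clusters.

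Discard every span $[j,k]$ with $N_k(x)-N_j(x)>(k-j)/2$. The remaining total length is at least $n/800$.

Consider a remaining span $[j,j+L]$, with cluster $K$. Call it *deep* if the maximum defining $u_j(K)$ is attained at some depth $h>L/(8d)$, and *shallow* otherwise. One of the two kinds has total length at least $n/1600$.

A family of disjoint intervals of positive length is determined by its set of endpoints, so there are at most $2^{n+1}$ families. Fix one, say $[j_l,k_l]$ with $k_1>k_2>\cdots$ and lengths $L_l$. We show that it arises as the deep family, or as the shallow family, with probability at most
$$
\prod_lC\,b^{-L_l/(16d)}\tag{4.6}
$$
in each case. This suffices, because $2^{n+2}(Cb^{-1/(16d)})^{n/1600}\le e^{-n}$ for $b$ large.

*Step 2: counting distinct clusters.* For fixed $x$, set
$$
Z^{k,L,h_0}(K)=\sum_{h\ge h_0}\ \sum_{Q'\subset Q_k(x)\text{ of depth }h}Z_{Q',\,b^{\gamma h-\delta L}m_{k-h}}(K).
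$$
Apply (3.4) with $r=(d+1)/\gamma$, so that $r\delta=1/(32d)$. This gives
$$
\mathbb E\sum_KZ^{k,L,h_0}(K)\le C\,b^{L/(32d)-h_0}.\tag{4.7}
$$
Each of these functions is a nonnegative combination of terms $\mathbf 1_{y\in K}\mathbf 1_{K\in\mathcal A}$ with $\mathcal A$ increasing. By (P2), any finite list $Z_1,Z_2,\dots$ of them satisfies
$$
\mathbb E\sum_{K_1,K_2,\dots\text{ distinct}}\ \prod_lZ_l(K_l)\le\prod_l\mathbb E\sum_KZ_l(K).\tag{4.8}
$$
The cluster of a deep span has $Z^{j_l,L_l,L_l/(8d)}\ge1$. So (4.7) and (4.8) prove (4.6) for the deep family.

*Step 3: shallow spans.* Suppose that $u_j(K)>0$ is attained at a cube $Q'$ of depth $h$. By maximality and (3.3), every cube $Q''$ of depth $h'$ in $Q'$ satisfies $|K\cap Q''|\le b^{-Dh'}|K\cap Q'|$. Hence $\mathrm{cont}_{Q'}(K)=1$ and $\mathrm{cont}_{Q_j(x)}(K)\ge b^{-Dh}$. For a shallow span of length $L$, this is at least $b^{-L/8}$.

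Let $\mathcal K_l$ be the set of clusters such that
$$
u_{k_l}(K)\ge b^{-\delta L_l},\qquad u_{k_i}(K)<b^{-\delta L_i}\ \text{ for all }i<l.
$$
A cluster with span $[j_l,k_l]$ belongs to $\mathcal K_l$, since otherwise it would link $j_l$ to some $k_i>k_l$. The sets $\mathcal K_l$ are disjoint, so (4.7) and (4.8) give
$$
\mathbb E\prod_l|\mathcal K_l|\le\prod_lC\,b^{L_l/(32d)}.
$$

Let $A_l$ be the event that $N_{k_l}(x)-N_{j_l}(x)\le L_l/2$ and that some $K\in\mathcal K_l$ has content at least $b^{-L_l/8}$ in $Q_{j_l}(x)$. If our intervals form the shallow family, then all the $A_l$ occur.

Condition on the configuration and on $Q_{k_l}(x)$. This determines $\mathcal K_1,\dots,\mathcal K_l$ and $A_1,\dots,A_{l-1}$. By Lemma 3.6, the conditional probability of $A_l$ is at most $|\mathcal K_l|\,b^{-L_l/8}$. Successive conditioning gives, with $0/0=0$,
$$
\mathbb E\prod_l\frac{\mathbf 1_{A_l}}{|\mathcal K_l|}\le\prod_lb^{-L_l/8}.
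$$
By the Cauchy–Schwarz inequality, $\mathbb P(\bigcap_lA_l)\le\prod_lCb^{-L_l/16+L_l/(64d)}$. This implies (4.6). ∎

*Proof of Proposition 2.3.* Suppose that $N_n(x)\le n/1600$ and that fewer than $n/100$ levels are covered. By Lemma 3.4, at least $n/200$ levels are regular, uncovered and laminar. By Lemma 4.1, this has probability at most $2^nb^{-n/200}\le e^{-n}$. Lemma 4.2 handles the remaining case. ∎

### 4.3 Cost of the shorts – Proposition 2.4

For $y\in Q$ and $0\le j\le k$, let $a_j(y)=\langle\nabla f\rangle_{Q_j(y)}$. We claim that, for $\eta$ small enough,
$$
Q\text{ not laminar}\ \Longrightarrow\ \big\langle|a_{k-h}|^\rho\big\rangle_Q\ge e^{\eta h}|a_k|^\rho\ \text{ for some }h\in\{1,\dots,k\}.\tag{4.9}
$$

The proposition then follows by induction on $k$, the case $k=0$ being trivial. If $Q$ is laminar, use Jensen's inequality and the induction hypothesis in its children. Otherwise use (4.9), the induction hypothesis in the cubes of depth $h$, and $N_k\le N_{k-h}+h$.

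To prove (4.9), assume that its conclusion fails. Then $a_k\ne0$, and we normalize $f$ so that $\xi=a_k$ is a unit vector. We show that $Q$ is laminar.

*Step 1: the increments are small.* By strict convexity, for every $\theta>0$ there is $C_\theta$ such that
$$
|v-\xi|^\rho\le\theta+C_\theta\big(|v|^\rho-1-\rho\,\xi\cdot(v-\xi)\big)\quad\text{for all }v\in\mathbb R^d.
$$
Hence $\langle|a_{k-h}-\xi|^\rho\rangle_Q\le\theta+C_\theta(e^{\eta h}-1)$. Set
$$
\Delta_r=a_{r-1}-a_r,\qquad R=\sum_{r=1}^kb^{-\gamma(k-r)}|\Delta_r|,\qquad \|R\|=\langle R^\rho\rangle_Q^{1/\rho}.
$$
Then
$$
\|R\|\le2\sum_{h\ge1}b^{-\gamma(h-1)}\big(\theta+C_\theta(e^{\eta h}-1)\big)^{1/\rho}.
$$
Choosing first $\theta$ and then $\eta$, we can make $\|R\|$ as small as we wish, uniformly in $k$.

*Step 2: a pointwise bound.* This step is a variant of the multiscale Poincaré inequality of [2]. Let $g(y)=f(y)-\xi\cdot y$, so that $\nabla g=\sum_{r=1}^k\Delta_r$ on $Q$.

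Let $Q'$ and $Q''=Q'+\ell e_m$ be adjacent children of $Q_i(y)$, where $\ell=b^{i-1}$. Then
$$
\langle g\rangle_{Q''}-\langle g\rangle_{Q'}=\sum_z\psi(z)\nabla_mg(z),\qquad \psi=\ell^{-d}\sum_{v=0}^{\ell-1}\mathbf 1_{Q'+ve_m}.
$$
The function $\psi$ is supported in $Q'\cup Q''$ and bounded by $\ell^{1-d}$. On each of the two cubes it is affine with slope $\pm\ell^{-d}$. So for $r<i$, it oscillates by at most $b^r\ell^{-d}$ on each cube of level $r$, and $\Delta_r$ has mean zero on such a cube. For every $r$, the term $\Delta_r$ therefore contributes at most $b^d\min(b^r,b^i)\langle|\Delta_r|\rangle_{Q_i(y)}$.

Any two children are joined by at most $db$ adjacent steps, and $\min(b^r,b^i)\le b^{\gamma r+(1-\gamma)i}$. Telescoping over $i=k-h$, we obtain
$$
|g(y)-\langle g\rangle_Q|\le C_b\,b^k\sum_{h=0}^{k-1}b^{-(1-\gamma)h}\langle R\rangle_{Q_{k-h}(y)}.\tag{4.10}
$$

*Step 3: the exceptional set.* Let $W$ be the union of the maximal cubes $Q'\subset Q$ such that
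$$
\sum_{Q'}R^\rho>b^{2d-Dh(Q')}\sum_QR^\rho .
$$
These cubes are disjoint, so $\mathrm{cont}_Q(W)\le b^{-2d}$. For $y\in Q\setminus W$,
$$
\langle R\rangle_{Q_{k-h}(y)}\le b^{(2d+(d-D)h)/\rho}\,\|R\|.
$$
Since $d\le5$, we have $(d-D)/\rho\le1.895/1.95<1-\gamma$. The sum in (4.10) is then dominated by a convergent geometric series, and $|g(y)-\langle g\rangle_Q|\le C_b\,b^k\|R\|$ outside $W$.

If $y,y'\in Q\setminus W$ lie in the same cluster, then $f(y)=f(y')$. Thus $|\xi\cdot(y-y')|\le2C_b\,b^k\|R\|$. By Step 1, this is at most $b^{k-2}/(2d)$ for $\eta$ small. Hence $Q$ is laminar. ∎

### 4.4 Power-law divergence – Theorem 2.2

From now on $b$ and $\eta$ are fixed. We first show that, for some $\kappa_0>0$,
$$
\sigma(p,\Lambda)\ge c\,\chi^{\kappa_0}\qquad\text{if }p<p_c\text{ and }\Lambda\ge\chi^{24}.\tag{4.11}
$$
Since $\sigma\ge1$, we may assume that $\chi$ is large, so that Proposition 2.3 applies. By monotonicity in $\Lambda$, we may take $\Lambda=\chi^{24}$.

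Let $\Psi$ be admissible, with energy $\mathcal E$. We short every cluster with $|K|\le\sqrt\Lambda$: let $f$ equal the mean of $\Psi$ on each such cluster, and $f=\Psi$ elsewhere. For these clusters,
$$
\sum_{y\in K}|f(y)-\Psi(y)|^2\le|K|^2\sum_{e\subset K\text{ open}}|\nabla\Psi(e)|^2\le\Lambda\sum_{e\subset K\text{ open}}|\nabla\Psi(e)|^2 .
$$
The field $f-\Psi$ is stationary, so $\mathbb E|f(0)-\Psi(0)|^2\le\mathcal E$. It follows that $\mathbb E\nabla f=e_1$ and $\mathbb E|\nabla f|^2\le C\mathcal E$.

Let $Q=Q_n(0)$, and let $\mathcal G$ be the event that all clusters meeting $Q$ have been shorted. By Markov's inequality,
$$
\mathbb P(\mathcal G^c)\le b^{nd}\chi/\sqrt\Lambda\le C/\chi .
$$
Set $\Theta=e^{-\eta N_n}$ on $\mathcal G$, and $\Theta=1$ on $\mathcal G^c$. Proposition 2.4 on $\mathcal G$, and Jensen's inequality on $\mathcal G^c$, give $|\langle\nabla f\rangle_Q|^\rho\le\langle|\nabla f|^\rho\,\Theta\rangle_Q$. Take expectations and use Hölder's inequality, with $\rho/2=39/40$:
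$$
1\le(C\mathcal E)^{39/40}\big(\mathbb E\langle\Theta^{40}\rangle_Q\big)^{1/40}.
$$
By Proposition 2.3,
$$
\mathbb E\langle\Theta^{40}\rangle_Q\le e^{-\eta n/40}+2e^{-n}+C/\chi .
$$
Since $n\ge2\log_b\chi$, this proves (4.11).

Finally, let $p\le p_c$ and $\Lambda<\chi(p)^{24}$. By (P1), there is $p'<p$ with $\chi(p')^{24}=\Lambda$. Then $\sigma(p,\Lambda)\ge\sigma(p',\Lambda)\ge c\Lambda^{\kappa_0/24}$. The case $(p_c,\infty)$ follows by monotonicity. This proves the first bound of the theorem with $\kappa=\kappa_0/24$, and the other two follow from (P1). ∎

## 5 Discussion of the assumptions

### 5.1 The dimension

The proof imposes two opposite conditions on $q$. Lemma 3.4 needs $q>3/2$, so that $\chi^{2q-3}$ diverges. Step 3 of Section 4.3 needs $d/q>d-2$, so that a function of small energy is small outside a set of small content. The two conditions are compatible exactly when $d<6$, which is the predicted range.

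Some restriction is necessary. For $d\ge11$, one has $\mathbb P_{p_c}(\mathrm{diam}(K_0)\ge r)\le Cr^{-2}$ [19, 8]. In every dimension, $\mathbb E|K_0|^3\le3\chi^5$ [1]. Splitting (1.2) at diameter $\chi^5$ gives $\sigma(p,\infty)\le C(1+\log\chi)$, so Theorem 2.2 is false for $d\ge11$. Our argument says nothing about $6\le d\le10$.

### 5.2 Stiff inclusions in the continuum

Let $F\subset\mathbb R^d$ be the closed $\frac14$-neighborhood, in the sup norm, of the union of $\mathbb Z^d$ and the open edges. Let $A^0$ be the effective conductivity of a unit conductor containing the stiff inclusions $F$, defined by the continuum analogue of the variational problem of Section 2.2.

A potential that is constant on the components of $F$ restricts to a lattice potential that is constant on clusters. Conversely, such a lattice potential can be interpolated by tensor products of the piecewise affine function equal to $1$ on $[-\frac14,\frac14]$ and to $0$ outside $[-\frac34,\frac34]$. Both operations preserve the mean gradient and increase the energy by at most a constant factor. Hence $A^0e_1\cdot e_1$ is comparable to $\sigma(p,\infty)$, and it is at least $c(p_c-p)^{-\kappa}$ for $d=3,4,5$.

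## References

[1] M. Aizenman and C. M. Newman, *Tree graph inequalities and critical behavior in percolation models*, J. Stat. Phys. 36 (1984).

[2] S. Armstrong, T. Kuusi and J.-C. Mourrat, *Quantitative Stochastic Homogenization and Large-Scale Regularity*, Springer, 2019.

[3] F. Chung, R. Graham, P. Frankl and J. Shearer, *Some intersection theorems for ordered sets and graphs*, J. Combin. Theory Ser. A 43 (1986).

[4] V. Dewan and S. Muirhead, *Upper bounds on the one-arm exponent for dependent percolation models*, Probab. Theory Related Fields 185 (2023).

[5] M. Duerinckx and A. Gloria, *Continuum percolation in stochastic homogenization and the effective viscosity problem*, arXiv:2108.09654.

[6] A. M. Dykhne, *Conductivity of a two-dimensional two-phase system*, Sov. Phys. JETP 32 (1971).

[7] A. L. Efros and B. I. Shklovskii, *Critical behaviour of conductivity and dielectric constant near the metal–non-metal transition threshold*, Phys. Status Solidi B 76 (1976).

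[8] R. Fitzner and R. van der Hofstad, *Mean-field behavior for nearest-neighbor percolation in $d>10$*, Electron. J. Probab. 22 (2017).

[9] D. Gérard-Varet and A. Girodroux-Lavigne, *Homogenization of stiff inclusions through network approximation*, arXiv:2106.06299.

[10] K. Golden, *Exponent inequalities for the bulk conductivity of a hierarchical model*, Comm. Math. Phys. 143 (1992).

[11] K. Golden, *Critical behavior of transport in lattice and continuum percolation models*, Phys. Rev. Lett. 78 (1997).

[12] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.

[13] C. Gu, T. Hutchcroft and X. Li, *Diffusivity and metric exponents for slightly supercritical percolation in high dimensions*, arXiv:2611.30115.

[14] H. J. Herrmann, B. Derrida and J. Vannimenus, *Superconductivity exponents in two- and three-dimensional percolation*, Phys. Rev. B 30 (1984), 4080.

[15] T. Hutchcroft, *Power-law bounds for critical long-range percolation below the upper-critical dimension*, Probab. Theory Related Fields 181 (2021).

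[16] V. Jikov, S. Kozlov and O. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[17] J. B. Keller, *A theorem on the conductivity of a composite medium*, J. Math. Phys. 5 (1964).

[18] H. Kesten, *Percolation Theory for Mathematicians*, Birkhäuser, 1982.

[19] G. Kozma and A. Nachmias, *Arm exponents in high dimensional percolation*, J. Amer. Math. Soc. 24 (2011).

[20] OpenAI, *Critical bond and site percolation on the cubic lattice*, preprint, 2026.

[21] J. P. Straley, *Critical exponents for the conductivity of random resistor lattices*, Phys. Rev. B 15 (1977).

[22] I. Webman, J. Jortner and M. H. Cohen, *Critical exponents for percolation conductivity in resistor networks*, Phys. Rev. B 16 (1977), 2593.
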